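# Comparison for second-order Bellman and Isaacs equations on the Wasserstein space with Lipschitz coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove comparison principles for the dynamic programming equations of McKean–Vlasov control with common noise, in the standard Crandall–Lions sense and in every dimension. The drift and both volatilities may depend on the state, the law and the control. They need only be Lipschitz, and may be unbounded and degenerate. The proof combines the finite-dimensional projection method of Soner, Tissot-Daguette and Zhang with a transport penalization and an entropic inf-convolution. Two counterexamples mark the limits of the results.

## 1. Introduction

### 1.1 The equations

Let $\mathcal P=\mathcal P_2(\mathbb R^d)$, with the 2-Wasserstein distance $W$, and let $Q=[0,T]\times\mathcal P$. Write $\mu(f)=\int f\,d\mu$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\|\mu\|=\mu(\langle x\rangle^2)^{1/2}$.

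A *triple* is an element $c=(b,\sigma,\sigma^0)$ of $\mathbb R^d\times\mathbb R^{d\times n}\times\mathbb R^{d\times n_0}$, with the Euclidean norm. Its entries are the drift, the idiosyncratic volatility and the common volatility. Put
$$\mathcal L_cf=b\cdot\nabla f+\tfrac12\operatorname{tr}\big((\sigma\sigma^\top+\sigma^0\sigma^{0\top})D^2f\big),\qquad \mathcal M_cf=\sigma^{0\top}\nabla f.$$

A *cylindrical function* is $\phi(t,\mu(f))$, with $f\in C_b^\infty(\mathbb R^d;\mathbb R^K)$ and $\phi=\phi(t,z)\in C^2(\mathbb R^{1+K})$. A *test function* is $\Phi=\phi(t,\mu(f))+\mu(g)$, where $g\in C^2$ has bounded Hessian. For $X\sim\mu$ and a square-integrable random triple $c$, set
$$\mathcal G[X,c]\Phi=\sum_k\partial_{z_k}\phi\,E\mathcal L_cf_k(X)+\frac12\sum_{k,l}\partial_{z_kz_l}\phi\;E\mathcal M_cf_k(X)\cdot E\mathcal M_cf_l(X)+E\mathcal L_cg(X).$$
This is the usual generator of the conditional law given the common noise. The double sum is the term containing the Lions derivative $\partial_\mu^2\Phi$.

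We study $\partial_tu+Hu=0$. An upper semicontinuous (usc) $u:Q\to\mathbb R$ is a *subsolution* if $\partial_t\Phi+H\Phi\ge0$ at every global maximum point of $u-\Phi$ with $t<T$, for every test function $\Phi$. Lower semicontinuous (lsc) *supersolutions* are defined with minima and the reverse inequality. Our test functions belong to the classes used in [CGKPR, CTQ, BCEQTZ], and a smaller class makes a comparison theorem stronger.

We consider two Hamiltonians.

**Controls common to all particles.** For $\theta=(i,j)$ in an arbitrary product set, let
$$H\Phi(t,\mu)=\sup_i\inf_j\big\{\mathcal G[X,c^\theta(t,X,\mu)]\Phi+\ell^\theta(t,\mu)\big\},\qquad X\sim\mu.\tag{I}$$
The reverse order of sup and inf is also allowed. Assume:

- **(I1)** $|c^\theta(t,x,\mu)|\le L(\langle x\rangle+\|\mu\|)$ and $\sup_\theta|\ell^\theta(t,\mu)|<\infty$.
- **(I2)** For each compact $\mathcal K\subset\mathcal P$, the $c^\theta$ are Lipschitz in $(x,\mu)\in\mathbb R^d\times\mathcal K$, uniformly in $t,\theta$.
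- **(I3)** The families $(c^\theta)$ and $(\ell^\theta)$ are equicontinuous at every point.

**Controls chosen particle by particle.** For a Polish space $A$ and Borel $c,\ell$, let
$$H\Phi(t,\mu)=\inf_{(X,\alpha)}\big\{\mathcal G[X,c(t,X,\mu,\alpha)]\Phi+E\ell(t,X,\mu,\alpha)\big\}.\tag{B}$$
The infimum is over all joint laws with $X\sim\mu$ and $\alpha\in A$. When $\sigma^0$ is uncontrolled, this is the Hamiltonian $\int\inf_a\{\cdots\}\,d\mu+\cdots$ of the *master Bellman equation*. Assume:

- **(B1)** $|c|\le L(\langle x\rangle+\|\mu\|)$ and $|\ell|\le L(\langle x\rangle^2+\|\mu\|^2)$.
- **(B2)** $|c(t,x,\mu,a)-c(t,y,\nu,a)|\le L(|x-y|+W(\mu,\nu))$.
- **(B3)** The families $(c(\cdot,a))_{a\in A}$ and $(\ell(\cdot,a))_{a\in A}$ are equicontinuous at every point.

### 1.2 Results

In Theorems A and B, $u$ is a subsolution and $w$ is a supersolution, with
$$u,\,-w\le C\|\mu\|^2,\qquad u(T,\cdot)\le w(T,\cdot).$$
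Let $\mathfrak g$ be the standard Gaussian law on $\mathbb R^d$, and let Ent denote relative entropy.

**Theorem A.** *For (I), under (I1)–(I3), $u\le w$ on $Q$.*

**Theorem B.** *For (B), under (B1)–(B3), $u(t,\mu)\le w(t,\mu)$ whenever $\operatorname{Ent}(\mu|\mathfrak g)<\infty$. If $u$ is continuous, then $u\le w$ on $Q$.*

Thus each equation has at most one continuous viscosity solution of quadratic growth with given terminal values. The value functions of [CGKPR] and [BCEQTZ] are shown there to be bounded continuous solutions in the standard sense. By Theorem B and a change of sign, they are the only ones.

**Theorem C.** *Let $d=1$.*

1. *The last assertion of Theorem B fails for bounded usc subsolutions.*
2. *Theorem B does not extend to games in which both players act particle by particle. For $H\Phi=\int\mathfrak h(\partial_\mu\Phi)\,d\mu$ with $\mathfrak h(p)=\max(-|p|,3|p|-2)$, comparison fails even for Lipschitz $u,w$.*

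### 1.3 Previous work and what is new

Pham and Wei [PW] derived a Bellman equation of type (I) and proved uniqueness for its lift to a Hilbert space. On $\mathcal P$ itself, the strongest results I know are the following.

- **Doubling of variables.** Bayraktar, Ekren and Zhang [BEZ], and the same authors with He [BEHZ1], treat state-independent common noise, using the Fourier metric of Soner and Yan [SY]. The 2026 paper [BEHZ2] allows $\sigma^0(x,\mu)$. It requires $d=1$ and a single uncontrolled, bounded, smooth $\sigma^0$, Lipschitz in a negative Sobolev norm. Solutions are defined through an augmented equation.
- **The master Bellman equation.** Cosso, Gozzi, Kharroubi, Pham and Rosestolato [CGKPR] stated uniqueness without common noise, for $\sigma$ of class $C^{1,2}$ and independent of $\mu$. Cheung, Tai and Qiu [CTQ] identified a difficulty in the supersolution argument and strengthened the definition of supersolution. Bayraktar et al. [BCEQTZ] keep that stronger definition and allow an uncontrolled $\sigma^0(t,x)$ of class $C^{1,2}$.
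- **Lipschitz data.** Zhou, Touzi and Zhang [ZTZ] treat general Lipschitz control problems. They use a different notion of solution, on a space of processes and with nonsmooth test functions.

Theorems A and B use the standard definition. They allow any dimension, any number of common noises, and control and law dependence in both volatilities, with no smoothness beyond Lipschitz continuity.

We do not cover the nonconvex semilinear equations of [DJS], or filtering equations with a reweighting term [WX; BEHZ2].

### 1.4 Method and credits

Soner, Tissot-Daguette and Zhang [STZ] prove comparison for occupied PDEs by extending an idea of Lions. They make the semisolutions coercive, optimize them over the fibres of $\mu\mapsto\mu(f)\in\mathbb R^K$, apply the finite-dimensional Crandall–Ishii lemma, and lift the jets back. Their equation is of first order in the measure. We observe that the same lifting also carries the Hessian in the variables $\mu(f)$.

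It remains to find a cylindrical penalization compatible with Lipschitz dynamics. We obtain one by applying a Fejér mollification, of the kind used by Cecchin and Delarue [CD], to $W^2$. We estimate it by synchronous coupling.

Theorem B is reduced to the setting of Theorem A by an entropic inf-convolution, which makes the relevant feedback controls Lipschitz. Entropy penalties were used for semilinear equations by Daudin and Seeger [DS].

## 2. Two elementary facts

**Euler steps.** Let $\xi,\xi^0$ be uniform on $\{\pm1\}^n$ and $\{\pm1\}^{n_0}$, independent of each other and of all other variables. Put
$$X^h=X+hb+\sqrt h(\sigma\xi+\sigma^0\xi^0),\qquad\mu^h=\operatorname{Law}(X^h\mid\xi^0).$$
Taylor's formula gives
$$\mu^h(f_k)=\mu(f_k)+\sqrt h\,E\mathcal M_cf_k(X)\cdot\xi^0+hR_k(\xi^0)+o(h),$$
where $ER_k=E\mathcal L_cf_k(X)$. Hence
$$E\Phi(t+h,\mu^h)=\Phi(t,\mu)+h\big(\partial_t\Phi+\mathcal G[X,c]\Phi\big)+o(h).\tag{2.1}$$

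Pairs of variables are always moved with the same $\xi,\xi^0$. Let $\Psi=\psi(\mu(f),\nu(f))$, and let $X\sim\mu$ and $Y\sim\nu$ move with triples $c(X)$ and $c'(Y)$. The right derivative of $E\Psi(\mu^h,\nu^h)$ at $h=0$ is
$$\mathcal G^{c,c'}\Psi=D_z\psi\cdot\mu(\mathcal L_cf)+D_{z'}\psi\cdot\nu(\mathcal L_{c'}f)+\tfrac12\operatorname{tr}(\Sigma\Sigma^\top D^2\psi).\tag{2.2}$$
Here $\Sigma\in\mathbb R^{2K\times n_0}$ has rows $\mu(\mathcal M_cf_k)$ followed by $\nu(\mathcal M_{c'}f_k)$.

**Continuity.** If $(t_k,\mu_k)\to(t,\mu)$, choose $X_k\sim\mu_k$ converging to $X\sim\mu$ almost surely and in $L^2$. By equicontinuity and uniform integrability, the triples converge in $L^2$ and the costs converge, uniformly over controls. In (B), controls are transferred between $X_k$ and $X$ by gluing. Thus, for cylindrical $\Phi$,
$$H\Phi(t,\mu)=H_f(t,\mu,D_z\phi,D_z^2\phi),\qquad H_f\text{ continuous}.\tag{2.3}$$

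## 3. Coercive approximation

This section applies to both Hamiltonians. For $r\ge0$, let
$$\zeta_r(x)=\frac{\langle x\rangle^4}{r^2+\langle x\rangle^2}.$$
Then $\zeta_r\le\langle x\rangle^2$, and $\zeta_r\ge\frac12\langle x\rangle^2$ for $|x|\ge r$. Also $\mu(\zeta_r)\to0$ as $r\to\infty$. Differentiation gives, uniformly in $r$,
$$\langle x\rangle|\nabla\zeta_r|+\langle x\rangle^2|D^2\zeta_r|\le C\zeta_r.\tag{3.1}$$

Both $\langle x\rangle^2$ and $\zeta_r/\langle x\rangle^2$ are nondecreasing in $|x|$. Chebyshev's association inequality therefore gives $\|\mu\|^2\mu(\zeta_r/\langle x\rangle^2)\le\mu(\zeta_r)$. Hence there is $\lambda_0=\lambda_0(L,d)$ such that
$$E|\mathcal L_c\zeta_r(X)|\le\lambda_0\,\mu(\zeta_r)\quad\text{if }X\sim\mu,\ |c|\le L(\langle X\rangle+\|\mu\|).\tag{3.2}$$
Both estimates pass to nonnegative combinations of the $\zeta_r$.

A *weight* is a function $\vartheta=\zeta_0+\sum_{j\ge1}\zeta_{r_j}$, with $r_j\ge2^j$ increasing. It is $C^2$, and $\vartheta(x')\le16\vartheta(x)$ when $\langle x'\rangle\le2\langle x\rangle$. Its partial sums satisfy
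$$\vartheta_j\ge\tfrac j2\langle x\rangle^2\quad\text{for }|x|\ge r_j.\tag{3.3}$$
So the sets $\{\mu:\mu(\vartheta)\le C\}$ are compact in $\mathcal P$. Every $\mu\in\mathcal P$ integrates some weight. Fix a weight for the rest of this section and the next.

We need a variational principle in the spirit of Borwein and Preiss.

**Lemma 1.** *Let $Z$ be a compact metric space and $e:Z\to(0,\infty)$ continuous. Let $G:Z\times\mathcal P\to\mathbb R$ be usc and bounded above, and let $\varepsilon>0$. There is $\zeta=\sum_{j\ge1}2^{-j}\zeta_{R_j}$ such that $G-e\,\mu(\zeta)$ attains its maximum at a point where $G\ge\sup G-\varepsilon$.*

*Proof.* Put $G_0=G$ and write $s_j=\sup G_j$. Inductively, choose $p_j=(z_j,\mu_j)$ with $G_{j-1}(p_j)>s_{j-1}-\varepsilon4^{-j}$. Then choose $R_j$ so large that
$$G_j=G_{j-1}-2^{-j}e\,\mu(\zeta_{R_j})$$
still satisfies $G_j(p_j)>s_{j-1}-\varepsilon4^{-j}$.

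For $k\ge j$ we have $G_j(p_k)\ge G_k(p_k)\ge s_{j-1}-2\varepsilon4^{-j}$. Consequently $e(z_k)\mu_k(\zeta_{R_j})\le2\varepsilon2^{-j}$. The second moments of the $\mu_k$ are therefore uniformly integrable, and $(p_k)$ has a limit point $p$.

Let $s_\infty=\lim s_j$, so that $s_\infty\ge s_0-\varepsilon$. Semicontinuity gives $G_j(p)\ge s_\infty$ for all $j$. Thus $G_\infty(p)\ge s_\infty\ge\sup G_\infty$. ∎

Call $v:Q\to[-\infty,\infty)$ *coercive* if it is usc and $v\le C-C^{-1}\mu(\vartheta)$ for some $C>0$. Its superlevel sets are compact. By a *cylindrical* subsolution or supersolution we mean one for which the inequality is required only for cylindrical $\Phi$, at points where the function is finite.

For coercive $v$, it suffices that $v-\phi(t,\mu(f))$ be maximal among points with $(t,\mu(f))$ near the given value. Indeed, $v$ is bounded above, so $\phi$ can be raised outside a smaller neighbourhood. The same applies to minima when $-v$ is coercive.

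**Lemma 2.** *For $\gamma>0$, let $e(t)=\gamma \exp((\lambda_0+1)(T-t))$ and*
$$u_\gamma=u-e(t)\mu(\vartheta),\qquad w_\gamma=w+e(t)\mu(\vartheta).$$
*Then $u_\gamma$ and $-w_\gamma$ are coercive. For cylindrical $\Phi$ and $t<T$:*

- *at maximum points of $u_\gamma-\Phi$, we have $\partial_t\Phi+H\Phi\ge\gamma\mu(\vartheta)$;*
- *at minimum points of $w_\gamma-\Phi$, we have $\partial_t\Phi+H\Phi\le-\gamma\mu(\vartheta)$.*

*Proof.* Coercivity follows from (3.3) and the growth assumption.

Let $u_\gamma-\Phi$ attain its maximum $m_0$ at $(\bar t,\bar\mu)$, with $\bar t<T$. Take $g_j\in C_b^\infty$ that separate measures and satisfy $\|g_j\|_{C^2}\le1$. For $s\in[-1,T]$, set
$$P_k=(t-\bar t)^2+\sum_{j\le k}2^{-j}\big(\mu(g_j)-\bar\mu(g_j)\big)^4,$$
$$G_k(t,s,\mu)=(u-\Phi-P_k)(t,\mu)-e(s)\mu(\vartheta_k)-k(t-s)^2.$$
The $G_k$ are usc and decrease in $k$, and $G_k(\bar t,\bar t,\bar\mu)\ge m_0$. For all large $k$, $G_k\le C-\frac\gamma2\mu(\vartheta_k)$ with $C$ independent of $k$.

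Lemma 1 gives $\zeta^k$ and a maximizer $(t_k,s_k,\mu_k)$ of $G_k-e(s)\mu(\zeta^k)$ at which $G_k\ge m_0-1/k$. The numbers $\mu_k(\vartheta_k)$ are bounded, so these points are relatively compact by (3.3). At any limit point, $G_j\ge m_0$ for every $j$. Letting $j\to\infty$ shows that the limit point is $(\bar t,\bar t,\bar\mu)$.

Put $g=\vartheta_k+\zeta^k$, which has bounded Hessian. For large $k$, optimality in $s$ gives
$$2k(t_k-s_k)=-(\lambda_0+1)e(s_k)\mu_k(g).$$
Test $u$ with $\Phi+P_k+k(t-s_k)^2+e(s_k)\mu(g)$. By dominated convergence in $j$, the contribution of $P_k$ is $o(1)$, uniformly over controls. By (3.2),
$$(\partial_t\Phi+H\Phi)(t_k,\mu_k)\ge e(s_k)\mu_k(g)-o(1)\ge\gamma\mu_k(\vartheta_k)-o(1).$$
Now use (2.3) and $\liminf\mu_k(\vartheta_k)\ge\bar\mu(\vartheta)$. The proof for $w$ is symmetric. ∎

## 4. A cylindrical transport penalization

For a pair of measures $(\mu,\nu)$, write $\Theta=\mu(\vartheta)+\nu(\vartheta)\ge2$.

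**Proposition 3.** *For each $\varepsilon\in(0,1)$ there is $\Psi(\mu,\nu)=\psi(\mu(f),\nu(f))$, with $f\in C_b^\infty(\mathbb R^d;\mathbb R^K)$ and $0\le\psi\in C^\infty(\mathbb R^{2K})$, such that:*

*(a) $\Psi(\mu,\mu)\le\varepsilon$.*

*(b) $W^2(\mu,\nu)\le3\Psi(\mu,\nu)+7\varepsilon\Theta$.*

*(c) If $c,c'$ are Borel fields of triples with*
$$|c(x)|,|c'(x)|\le\Lambda\langle x\rangle,\qquad|c(x)-c'(y)|\le\Lambda\big(|x-y|+W(\mu,\nu)\big),$$
*then $\mathcal G^{c,c'}\Psi(\mu,\nu)\le(1+34\Lambda^2)\big(\Psi(\mu,\nu)+\varepsilon\Theta\big)$.*

*Proof.* **Construction.** Choose $R\ge1$ such that
$$\langle x\rangle^2\le\varepsilon\vartheta(x)\quad\text{for }|x|>R,\tag{4.1}$$
and put $s=\varepsilon/(8dR^2)$. Let $\mathbb T=\mathbb R^d/(4R\mathbb Z)^d$, with normalized Lebesgue measure, flat distance $d_{\mathbb T}$ and Wasserstein distance $W_{\mathbb T}$. Its squared diameter is $4dR^2$, and $d_{\mathbb T}(x,y)=|x-y|$ for $|x|,|y|\le R$.

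Take a product Fejér kernel $\kappa$ on $\mathbb T$ with $\int d_{\mathbb T}(x,0)^2\kappa(x)\,dx\le s$. Write
$$\kappa(x-y)=1+\sum_{k\le K}a_kf_k(x)f_k(y),$$
where the $f_k$ are real trigonometric functions of mean zero. Set $\rho_z=1+\sum_ka_kz_kf_k$. Then $\rho_{\mu(f)}=\kappa*\mu$, and $\rho_z$ is a probability density for all small $z$.

Let $\psi_0(z,z')=W_{\mathbb T}^2(\rho_z,\rho_{z'})$ when both functions are nonnegative, and let $\psi_0=0$ otherwise. This function is bounded and Borel. Let $\varpi$ be a smooth probability density supported in a small ball on which $\rho_v\ge0$. Define
$$\psi(z,z')=\iint\psi_0\big((1-s)z+sv,\,(1-s)z'+sv'\big)\,\varpi(v)\varpi(v')\,dv\,dv'.$$
This is a rescaled convolution, hence smooth. Moreover, $\Psi$ is the average over $v,v'$ of
$$\Psi_{v,v'}(\mu,\nu)=W_{\mathbb T}^2\big((1-s)\kappa*\mu+s\rho_v,\ (1-s)\kappa*\nu+s\rho_{v'}\big).$$
Since $\Psi_{v,v'}(\mu,\mu)\le4dR^2s$, (a) holds.

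**A coupling.** Fix $v,v'$. Take independent $X\sim\mu$, $Z\sim\kappa$, $S\sim\rho_v$ and $\tau\in\{0,1\}$, with $P(\tau=0)=s$. Let $\hat X\in\mathbb T$ equal $X+Z$ if $\tau=1$, and $S$ otherwise. Construct $Y\sim\nu$ and $Z',S',\tau',\hat Y$ in the same way.

Glue the two systems so that $(\hat X,\hat Y)$ is optimally coupled. Let $V\in\mathbb R^d$ be a shortest representative of $\hat X-\hat Y$. Then $E|V|^2=\Psi_{v,v'}(\mu,\nu)$.

On the event $G=\{\tau=\tau'=1,\ |X|\le R,\ |Y|\le R\}$,
$$|X-Y|\le|V|+d_{\mathbb T}(Z,0)+d_{\mathbb T}(Z',0).$$
Splitting $G^c$ according to whether $|X|\vee|Y|>R$ gives
$$E\big[1_{G^c}(\langle X\rangle^2+\langle Y\rangle^2)\big]\le2\varepsilon\Theta+4s(1+R^2)\le3\varepsilon\Theta.$$
Consequently
$$W^2(\mu,\nu)\le E|X-Y|^2\le3E|V|^2+6s+6\varepsilon\Theta\le3E|V|^2+7\varepsilon\Theta.$$
Averaging over $v,v'$ proves (b).

**The generator.** Put $\hat c=(\hat b,\hat\sigma,\hat\sigma^0)=\tau c(X)-\tau'c'(Y)$. Use the Lipschitz bound on $G$ and the growth bound on $G^c$ to get
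$$E|\hat c|^2\le4\Lambda^2E|X-Y|^2+6\Lambda^2\varepsilon\Theta\le34\Lambda^2\big(E|V|^2+\varepsilon\Theta\big).$$

Make an Euler step. Given $\xi^0$, the point $\hat X+\tau(X^h-X)$ has law $(1-s)\kappa*\mu^h+s\rho_v$. The analogous statement holds for $\hat Y$. Therefore
$$\begin{aligned}E\Psi_{v,v'}(\mu^h,\nu^h)&\le E\big|V+h\hat b+\sqrt h(\hat\sigma\xi+\hat\sigma^0\xi^0)\big|^2\\&\le(1+h)E|V|^2+(h+h^2)E|\hat c|^2.\end{aligned}$$
Insert the bound on $E|\hat c|^2$ and average over $v,v'$. Differentiating at $h=0$ with (2.2) proves (c). ∎

## 5. Projection and proof of Theorem A

We use the following form of [CIL, Theorem 3.2]. Let $U,-V$ be real usc functions on a Euclidean space, and let $\varphi\in C^2$. Suppose $U(y)-V(y')-\varphi(y,y')$ has a local maximum. At that point, for each $\iota>0$, there are symmetric matrices $\mathsf X,\mathsf Y$ with
$$(D_y\varphi,\mathsf X)\in\bar J^{2,+}U,\quad(-D_{y'}\varphi,\mathsf Y)\in\bar J^{2,-}V,\quad\operatorname{diag}(\mathsf X,-\mathsf Y)\le D^2\varphi+\iota I.\tag{5.1}$$

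**Proposition 4.** *Assume (I1)–(I3). Let $u$ be a cylindrical subsolution and $w$ a cylindrical supersolution, with $u$ and $-w$ coercive. If $u(T,\cdot)\le w(T,\cdot)$, then $u\le w$.*

*Proof.* Suppose $(u-w)(t_0,\mu_0)\ge\beta(T+2)$ for some $\beta>0$.

**Step 1: doubling.** By coercivity, $u(t,\mu)\ge w(s,\nu)$ forces $\mu,\nu$ into a fixed compact set $\mathcal K=\{\mu(\vartheta)\le C_0\}$. Choose $\Lambda$ so that the hypotheses of Proposition 3(c) hold for $c^\theta(t,\cdot,\mu)$ and $c^\theta(t,\cdot,\nu)$, for all $t,\theta$ and all $\mu,\nu\in\mathcal K$. Put $\lambda=1+34\Lambda^2$.

For $k\ge N\ge2$, take $\Psi$ from Proposition 3 with $\varepsilon=N^{-2}$. Set
$$\varphi(t,z,s,z')=\beta(T-t)+Ne^{\lambda(T-t)}\psi(z,z')+k(t-s)^2,$$
$$\Xi=u(t,\mu)-w(s,\nu)-\varphi(t,\mu(f),s,\nu(f)).$$
The maximum of $\Xi$ is attained. By (a), it is at least $\beta$ for large $N$. By (b), every maximizer satisfies
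$$\mu,\nu\in\mathcal K,\qquad k(t-s)^2\le C,\qquad W^2(\mu,\nu)\le C/N,\tag{5.2}$$
with $C$ independent of $N,k$.

For large $N$, every maximizer also has $t,s<T$. Otherwise compactness and semicontinuity would produce $\mu$ with $(u-w)(T,\mu)\ge\beta$.

**Step 2: projection.** Following [STZ], define
$$U(t,z)=\max_{\mu(f)=z}u(t,\mu),\qquad V(s,z')=\min_{\nu(f)=z'}w(s,\nu).$$
Use the values $-\infty$ and $+\infty$, respectively, for empty fibres and for times outside $[0,T]$. The superlevel sets of $U$ and $-V$ are continuous images of compact sets, so both functions are usc.

Replace them by $U\vee(-M)$ and $V\wedge M$, with $M$ large. A maximizer of $\Xi$ projects to a local maximizer $(t,z,s,z')$ of $U-V-\varphi$, at which neither truncation is active. Apply (5.1) with $\iota=1/k$.

**Step 3: lifting the jets.** By definition of $\bar J^{2,+}$, there are points $(t_j,z_j)\to(t,z)$ with $U(t_j,z_j)\to U(t,z)$, and $C^2$ functions $\phi_j$ touching $U$ from above there. Their first two derivatives at these points converge to $(D_{(t,z)}\varphi,\mathsf X)$.

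For large $j$, choose $\mu_j$ with $\mu_j(f)=z_j$ and $u(t_j,\mu_j)=U(t_j,z_j)$. Since $u(t',\mu')\le U(t',\mu'(f))$ everywhere, $\phi_j(t',\mu'(f))$ touches $u$ from above at $(t_j,\mu_j)$.

By coercivity, a subsequence of $(\mu_j)$ converges to some $\mu$ with $\mu(f)=z$ and $u(t,\mu)=U(t,z)$. By (2.3),
$$\partial_t\varphi+H_f(t,\mu,D_z\varphi,\mathsf X_{zz})\ge0.$$
In the same way we find $\nu$ with $\nu(f)=z'$, $w(s,\nu)=V(s,z')$ and
$$-\partial_s\varphi+H_f(s,\nu,-D_{z'}\varphi,\mathsf Y_{z'z'})\le0.$$
The point $(t,\mu,s,\nu)$ again maximizes $\Xi$, so it satisfies (5.2).

**Step 4: conclusion.** Subtract the two inequalities, and bound the difference of Hamiltonians by a supremum over $\theta$. By (5.1) and (2.2),
$$\beta+\lambda Ne^{\lambda(T-t)}\Psi\le\sup_\theta\Big\{Ne^{\lambda(T-t)}\mathcal G^{c^\theta(t,\cdot,\mu),\,c^\theta(s,\cdot,\nu)}\Psi+\ell^\theta(t,\mu)-\ell^\theta(s,\nu)\Big\}+\frac{C_N}k.$$
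Let $k\to\infty$ along a subsequence on which the points converge. By the equicontinuity established in Section 2, the inequality holds at the limit, where $s=t$. Proposition 3(c) then gives
$$\beta\le\frac{2C_0\lambda e^{\lambda T}}N+\sup_\theta|\ell^\theta(t,\mu)-\ell^\theta(t,\nu)|.$$
By (5.2) and (I3), the right side tends to zero as $N\to\infty$. This is a contradiction. ∎

*Proof of Theorem A.* Given $(t_0,\mu_0)$, choose a weight with $\mu_0(\vartheta)<\infty$. Lemma 2 and Proposition 4 give $u_\gamma\le w_\gamma$. Evaluate at $(t_0,\mu_0)$ and let $\gamma\to0$. ∎

## 6. Proof of Theorem B

Controls in (B) can depend on $x$ discontinuously, so Proposition 4 does not apply directly. We replace $w$ by a supersolution that needs only a fixed family of Lipschitz randomized feedbacks.

Fix $(t_0,\mu_0)$ and a weight with $\mu_0(\vartheta)<\infty$. Fix $\chi_1\in C_c^\infty(\mathbb R^d;\mathbb R^d)$, supported in $\{|x|\le2\}$ and equal to the identity near $\{|x|\le1\}$.

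Consider parameters $N>0$, $\varepsilon\in(0,1)$ and $0<\delta\le\gamma$. With $R$ as in (4.1), put
$$\chi(x)=R\chi_1(x/R),\qquad\omega(x,y)=|\chi(x)-\chi(y)|^2.$$
For $\pi\in\mathcal P_2(\mathbb R^{2d})$ with marginals $\pi_1,\pi_2$, define
$$\mathcal S(\pi)=\operatorname{Ent}(\pi\,|\,\mathfrak g\otimes\pi_2),\qquad J(\pi)=N\pi(\omega)+\gamma\pi_1(\vartheta)+\delta\mathcal S(\pi).$$
With $\Theta=\pi_1(\vartheta)+\pi_2(\vartheta)$, inequality (4.1) implies
$$W^2(\pi_1,\pi_2)\le\int|x-y|^2d\pi\le\pi(\omega)+4\varepsilon\Theta.\tag{6.1}$$

### 6.1 Growth of $J$ under a shared control

**Lemma 5.** *Let $(X,Y)\sim\pi$ have marginals $\rho,\nu$, with $J(\pi)$ and $\Theta$ finite. Suppose $\alpha$ is conditionally independent of $X$ given $Y$. Move $X,Y$ by Euler steps with triples $c(t,X,\rho,\alpha)$ and $c(t,Y,\nu,\alpha)$, and put $\pi^h=\operatorname{Law}(X^h,Y^h\mid\xi^0)$. Then*
$$EJ(\pi^h)\le J(\pi)+C_1h\big(J(\pi)+N\varepsilon\Theta\big)+o(h),$$
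*where $C_1$ depends only on $L$, $\chi_1$ and the dimensions.*

*Proof.* We treat the three terms of $J$ in turn.

*Transport.* Let $B=\{|X|\vee|Y|>R\}$ and $Z=\langle X\rangle\vee\langle Y\rangle$. Use primes for the triple of $Y$. Off $B$, the generator of the pair applied to $\omega$ equals
$$2(X-Y)\cdot(b-b')+|\sigma-\sigma'|^2+|\sigma^0-\sigma^{0\prime}|^2.$$
This is at most $C\big(\omega(X,Y)+W^2(\rho,\nu)\big)$.

By scaling, $|D^2\omega|\le C$ independently of $R$, and $\nabla\omega(0)=0$. So on $B$ the generator is at most $C(Z^2+EZ^2)$. Since $B$ is a superlevel set of $Z$,
$$P(B)\,EZ^2\le E[1_BZ^2]\le\varepsilon\Theta.$$
By (6.1), the rate of increase of $E\pi^h(\omega)$ is at most $C(\pi(\omega)+\varepsilon\Theta)$.

*Weight.* For small $h$ we have $|X^h-X|\le\frac12\langle X\rangle$. The doubling property of $\vartheta$ and (3.1) justify dominated convergence in Taylor's formula. By (3.2), the rate of increase of $E\vartheta(X^h)$ is at most $\lambda_0\rho(\vartheta)$.

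*Entropy.* Let $\mathcal F=\sigma(Y,\alpha,\xi,\xi^0)$. Then $\operatorname{Law}(X|\mathcal F)=\operatorname{Law}(X|Y)$, which is absolutely continuous. For small $h$, $X^h=\mathsf T(X)$, where
$$\mathsf T(x)=x+\big(hb+\sqrt h(\sigma\xi+\sigma^0\xi^0)\big)(t,x,\rho,\alpha)$$
is an $\mathcal F$-measurable bi-Lipschitz bijection.

The pair $(Y^h,\xi^0)$ is $\mathcal F$-measurable. Convexity of entropy and a change of variables give
$$\begin{aligned}E\mathcal S(\pi^h)&\le E\operatorname{Ent}\big(\operatorname{Law}(X^h|\mathcal F)\,\big|\,\mathfrak g\big)\\&=\mathcal S(\pi)+\tfrac12E(|X^h|^2-|X|^2)-E\log\det D\mathsf T(X).\end{aligned}$$
Almost everywhere, $|D\mathsf T-I|\le C\sqrt h$. Hence $\log\det D\mathsf T\ge\operatorname{tr}(D\mathsf T-I)-Ch$. The terms of order $\sqrt h$ in the trace have mean zero. Therefore
$$E\mathcal S(\pi^h)\le\mathcal S(\pi)+Ch\|\rho\|^2.$$
Finally, $\delta\|\rho\|^2\le\gamma\rho(\vartheta)\le J(\pi)$. ∎

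### 6.2 Lipschitz feedbacks

Let $\mathcal Q$ consist of the probability kernels $q(da|x)=r(x,a)\mathfrak m(da)$, where $\mathfrak m$ is a probability measure on $A$, $r>0$ is Borel, and
$$|\log r(x,a)-\log r(x',a)|\le\frac{8N\|\chi\|_\infty}\delta\,|\chi(x)-\chi(x')|.\tag{6.2}$$
Let $H^{\mathcal Q}$ be (B) with the infimum restricted to $\operatorname{Law}(\alpha|X)=q(\cdot|X)$, $q\in\mathcal Q$. Then $H^{\mathcal Q}\ge H$.

**Lemma 6.** *$H^{\mathcal Q}$ has the form (I) and satisfies (I1)–(I3).*

*Proof.* Define $\ell^q=\iint\ell\,dq\,d\mu$ and $c^q=(\bar b,\bar\sigma,\bar\sigma^0)$, where
$$\bar b=\int b\,dq,\quad\bar\sigma^0=\int\sigma^0dq,\quad\bar\sigma=\Big(\int\big[\sigma\sigma^\top+(\sigma^0-\bar\sigma^0)(\sigma^0-\bar\sigma^0)^\top\big]dq\Big)^{1/2}.$$
Conditioning on $X$ shows that $c^q$ gives the same generator as the randomized control. Also $|c^q|^2=\int|c|^2dq$, which gives (I1).

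Replace $\mathfrak m$ by $q(\cdot|0)$, so that $r(0,\cdot)=1$. By (6.2), $r$ and $\sqrt r$ are bounded and Lipschitz in $x$, uniformly in $q,a$. They equal $1$ for $|x|\ge2R$. Multiplication by them therefore preserves (I2) and (I3) for functions with the growth (I1), uniformly in $q$. This handles $\bar b$ and $\bar\sigma^0$. The coupling argument of Section 2 gives equicontinuity of $(\ell^q)$.

Finally, $\bar\sigma=(S^*S)^{1/2}$, where $S:\mathbb R^d\to L^2(\mathfrak m;\mathbb R^{n+n_0})$ is given by
$$Sv=\sqrt r\,\big(\sigma^\top v,\ (\sigma^0-\bar\sigma^0)^\top v\big).$$
By the previous paragraph, $S$ satisfies (I2) and (I3) in Hilbert–Schmidt norm. So does $\bar\sigma$, by the Araki–Yamagami inequality [AY]:
$$\|(S^*S)^{1/2}-(S'^*S')^{1/2}\|_{HS}\le\sqrt2\,\|S-S'\|_{HS}.\qquad∎$$

### 6.3 The entropic inf-convolution

Put $\lambda=C_1+1$ and $\eta(t)=e^{\lambda(T-t)}$. Fix $\gamma>0$. Choose $N$ so large that, for all arguments with $\Theta=\rho(\vartheta)+\nu(\vartheta)<\infty$,
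$$u_\gamma(T,\rho)-w_\gamma(T,\nu)\le\gamma+NW^2(\rho,\nu)-\tfrac\gamma2\Theta,\tag{6.3}$$
$$|\ell(t,x,\rho,a)-\ell(t,y,\nu,a)|\le\gamma+\tfrac N2\big(|x-y|^2+W^2(\rho,\nu)\big)+\tfrac\gamma4\big(\vartheta(x)+\vartheta(y)+\Theta\big).\tag{6.4}$$

To see that (6.3) can be achieved, consider $u(T,\rho)-w(T,\nu)-\frac\gamma2\Theta$. It is bounded above, and the set where it is at least $\gamma$ is compact and misses the diagonal. For (6.4), apply the same argument to the supremum over $a$ of the left side minus the last term, using (B1) and (B3).

Next choose $\varepsilon$ with
$$N\varepsilon(4+C_1e^{\lambda T})\le\gamma/2,\tag{6.5}$$
and fix the corresponding $R$. The parameter $\delta\in(0,\gamma]$ remains arbitrary. Define
$$\hat w(t,\rho)=\inf_{\pi_1=\rho}\big\{w_\gamma(t,\pi_2)+\eta(t)J(\pi)\big\}.$$
Relative entropy is jointly lsc, so the expression in braces has compact sublevel sets in $(t,\pi)$. Hence finite infima are attained, and $-\hat w$ is coercive.

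**Proposition 7.** *If $\Phi$ is cylindrical and $\hat w-\Phi$ has a finite minimum at $(\bar t,\bar\rho)$, with $\bar t<T$, then $\partial_t\Phi+H^{\mathcal Q}\Phi\le\gamma$ there.*

*Proof.* Write $\Phi=\phi(t,\rho(f))$. We may assume that $1,f_1,\dots,f_K$ are linearly independent and that the minimum is zero. Let $\bar\pi$ attain $\hat w(\bar t,\bar\rho)$, and put $\bar\nu=\bar\pi_2$ and $\bar m=\bar\rho(f)$. For all $(t,\pi)$,
$$w_\gamma(t,\pi_2)\ge\phi(t,\pi_1(f))-\eta(t)J(\pi),\tag{6.6}$$
with equality at $(\bar t,\bar\pi)$.

**Step 1: the form of $\bar\pi$.** For $p\in\mathbb R^K$, define
$$\Pi_p(dx|y)=\exp\Big(\frac{p\cdot f(x)-N\omega(x,y)-\gamma\vartheta(x)-g(p,y)}\delta\Big)\mathfrak g(dx),$$
where $g(p,y)$ makes the total mass one. Directly from the definition of entropy, if $\pi_2=\nu$ then
$$J(\pi)=p\cdot\pi_1(f)-\nu(g(p,\cdot))+\delta\operatorname{Ent}\big(\pi\,\big|\,\Pi_p(dx|y)\nu(dy)\big).\tag{6.7}$$

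Put $\bar p=D_z\phi(\bar t,\bar m)/\eta(\bar t)$. The functional $J$ is convex on $\{\pi_2=\bar\nu\}$. Applying (6.6) along segments starting at $\bar\pi$ shows that $\bar\pi$ minimizes $J(\pi)-\bar p\cdot\pi_1(f)$ on this set. By (6.7),
$$\bar\pi=\Pi_{\bar p}(dx|y)\,\bar\nu(dy).$$

**Step 2: a second-order expansion.** The function $g$ is a smooth function of $(p,\chi(y))$. Its gradient $D_pg$ is the mean of $f$ under $\Pi_p(\cdot|y)$, and $\delta D_p^2g$ is the covariance. By linear independence and boundedness of $\chi$, $D_p^2g$ is uniformly positive definite for $p$ near $\bar p$.

Let $F=(g,D_pg,D_p^2g)(\bar p,\cdot)\in C_b^\infty$, and write $\nu(F)=(v_0,v,B)$. At $\bar\nu$ we have $v=\bar m$. Define
$$I(m,\nu)=\inf\{J(\pi):\pi_1(f)=m,\ \pi_2=\nu\}.$$

The inverse function theorem gives $r_0>0$, independent of $\nu$, with the following property. If $|m-v|\le2r_0$, the equation $\nu(D_pg(p,\cdot))=m$ has a solution
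$$p=\bar p+B^{-1}(m-v)+O(|m-v|^2).$$
For this $p$, (6.7) gives $I(m,\nu)=p\cdot m-\nu(g(p,\cdot))$. Taylor expansion then yields a constant $C$ such that the $C^2$ function
$$\tilde I(m,v_0,v,B)=\bar p\cdot m-v_0+\tfrac12(m-v)^\top B^{-1}(m-v)+C|m-v|^3$$
satisfies
$$I(m,\nu)\le\tilde I(m,\nu(F))\le I(m,\nu)+2C|m-v|^3\quad\text{for }|m-v|\le2r_0.\tag{6.8}$$

**Step 3: a test function for $w_\gamma$.** For $\iota>0$, put $\phi_\iota(t,m)=\phi(t,m)-\iota|m-\bar m|^2$ and
$$\Gamma(t,\mathbf y)=\max_{|m-\bar m|\le r_0}\big\{\phi_\iota(t,m)-\eta(t)\tilde I(m,\mathbf y)\big\}.$$
At $(\bar t,\bar\nu(F))$, (6.6) and (6.8) show that $\bar m$ is a maximizer even when $\iota=0$. For $\iota>0$ it is therefore unique and nondegenerate. By the implicit function theorem and the envelope formula, $\Gamma$ is $C^2$ near that point.

Again by (6.6) and (6.8), $w_\gamma(t,\nu)\ge\Gamma(t,\nu(F))$ when $\nu(F)$ is near $\bar\nu(F)$, with equality at $(\bar t,\bar\nu)$. Lemma 2 thus supplies $(Y,\alpha)$, with $Y\sim\bar\nu$, such that
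$$\partial_t\Gamma+\mathcal G[Y,c']\Gamma+E\ell(\bar t,Y,\bar\nu,\alpha)\le\iota-\gamma\bar\nu(\vartheta),\tag{6.9}$$
where $c'=c(\bar t,Y,\bar\nu,\alpha)$.

**Step 4: transferring the control.** Given $(Y,\alpha)$, draw $X$ from $\Pi_{\bar p}(\cdot|Y)$. Then $(X,Y)\sim\bar\pi$, and $X$ is conditionally independent of $\alpha$ given $Y$.

Let $\mathfrak m$ be the law of $\alpha$. By Bayes' formula, $\operatorname{Law}(\alpha|X=x)=r(x,a)\mathfrak m(da)$, where $r(x,\cdot)$ is the normalization of
$$a\longmapsto E\big[e^{-(N\omega(x,Y)+g(\bar p,Y))/\delta}\,\big|\,\alpha=a\big].$$
All factors depending only on $x$ have cancelled. Since
$$|\omega(x,y)-\omega(x',y)|\le4\|\chi\|_\infty|\chi(x)-\chi(x')|,$$
the density $r$ satisfies (6.2). Thus $(X,\alpha)$ is admissible for $H^{\mathcal Q}$, whatever $\Phi$ is.

**Step 5: the inequality.** Move $(X,Y)$ as in Lemma 5, and put $c=c(\bar t,X,\bar\rho,\alpha)$. Both $\pi_1^h(f)-\bar m$ and $\pi_2^h(F)-\bar\nu(F)$ are $O(\sqrt h)$. By (6.8) and the definition of $\Gamma$,
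$$\phi_\iota(\bar t+h,\pi_1^h(f))\le\Gamma(\bar t+h,\pi_2^h(F))+\eta(\bar t+h)J(\pi^h)+O(h^{3/2}),$$
with equality at $h=0$. Take expectations and use (2.1), Lemma 5 and $\lambda=C_1+1$. This gives
$$\partial_t\Phi+\mathcal G[X,c]\Phi\le\partial_t\Gamma+\mathcal G[Y,c']\Gamma-J(\bar\pi)+C_1e^{\lambda T}N\varepsilon\Theta+C'\iota.$$
By (B1), $C'$ is independent of $\iota$ and of the control.

By (6.4) and (6.1),
$$E\ell(\bar t,X,\bar\rho,\alpha)\le E\ell(\bar t,Y,\bar\nu,\alpha)+\gamma+N\bar\pi(\omega)+\big(4N\varepsilon+\tfrac\gamma2\big)\Theta.$$
Add these two inequalities. Use (6.9), (6.5) and $J(\bar\pi)\ge N\bar\pi(\omega)+\gamma\bar\rho(\vartheta)$. The result is
$$\partial_t\Phi+H^{\mathcal Q}\Phi\le\gamma+(C'+1)\iota.$$
Let $\iota\to0$. ∎

### 6.4 Conclusion

By Proposition 7, $\hat w+\gamma(1+T-t)$ is a cylindrical supersolution for $H^{\mathcal Q}$. Since $H^{\mathcal Q}\ge H$, $u_\gamma$ is a cylindrical subsolution. The two are ordered at $T$ by (6.3), (6.1) and (6.5). Lemma 6 and Proposition 4 show that they are ordered everywhere.

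Neither $N$ nor $R$ depends on $\delta$. Letting $\delta\to0$, we obtain, for every $\pi$ with $\mathcal S(\pi)<\infty$,
$$u_\gamma(t_0,\pi_1)\le w_\gamma(t_0,\pi_2)+e^{\lambda T}\big(N\pi(\omega)+\gamma\pi_1(\vartheta)\big)+\gamma(1+T).\tag{6.10}$$

Suppose first that $\operatorname{Ent}(\mu_0|\mathfrak g)<\infty$. We use the block approximation familiar from entropic transport [CDPS]. Partition $\mathbb R^d$ into finitely many Borel sets $E_i$ on which $\chi$ oscillates by at most $s$. Omitting null cells, let
$$\pi=\sum_i\frac{\mu_0|_{E_i}\otimes\mu_0|_{E_i}}{\mu_0(E_i)}.$$
Both marginals equal $\mu_0$, and $\pi(\omega)\le s^2$. The density of $\pi$ with respect to $\mu_0\otimes\mu_0$ is bounded, so $\mathcal S(\pi)<\infty$.

Suppose instead that $u$ is continuous and $\mu_0$ is arbitrary. Let $\pi=\operatorname{Law}(Y+sZ,Y)$, where $s\le1$, $Y\sim\mu_0$, and $Z$ is independent and uniform on the unit ball. Then $\mathcal S(\pi)<\infty$ and $\pi_1(\vartheta)\le16\mu_0(\vartheta)$. As $s\to0$, we have $\pi_1\to\mu_0$ and $\pi(\omega)\to0$.

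In both cases, letting $s\to0$ in (6.10) gives $u(t_0,\mu_0)\le w(t_0,\mu_0)+C\gamma$, with $C$ independent of $\gamma$. Let $\gamma\to0$. ∎

## 7. Proof of Theorem C

Let $\mathsf d(\mu)=\min_{y\in\mathbb R}\int|x-y|\,\mu(dx)$, a 1-Lipschitz function on $\mathcal P$. Write $\mathsf d(X)$ for $\mathsf d(\operatorname{Law}X)$.

Let $X\sim\mu$ have median $x_0$. By randomizing on $\{X=x_0\}$, we can choose $\alpha\in\{\pm1\}$ with $E\alpha=0$ and $\alpha(X-x_0)=|X-x_0|$. For bounded $V$ and $h\ge0$, it follows that
$$\mathsf d(X+V)\ge\mathsf d(X)+E[\alpha V],\qquad\mathsf d(X+h\alpha)=\mathsf d(X)+h.\tag{7.1}$$

**Part 1.** In (B), take $A=[-1,1]$, $b=a$ and $\sigma=\sigma^0=\ell=0$. Let $u$ be the indicator of the closed set of Dirac masses, and let
$$w(t,\mu)=\big(1-\mathsf d(\mu)-(T-t)\big)^+.$$

The function $u$ is independent of time and invariant under push-forward by diffeomorphisms. So at a maximum of $u-\Phi$ we have $\partial_t\Phi\ge0$ and $\partial_\mu\Phi=0$ $\mu$-almost everywhere. Hence $u$ is a subsolution.

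By (7.1), $w$ is constant along $(t+h,\operatorname{Law}(X+h\alpha))$. At a minimum of $w-\Phi$ this gives $\partial_t\Phi+E[\alpha\,\partial_\mu\Phi(X)]\le0$. Hence $w$ is a supersolution.

We have $u\le w$ at time $T$, but $u(t,\delta_0)>w(t,\delta_0)$ for $t<T$.

**Part 2.** Take $u=-\mathsf d$ and $w=-\frac12\mathsf d-\frac12(T-t)$.

At a maximum of $u-\Phi$, we have $\partial_t\Phi\ge0$. Put $P=-\partial_\mu\Phi(X)$. Perturb $X$ to $X+hV$ and use $\mathsf d(X+hV)\le E|X+hV-x_0|$. This gives
$$E[PV]\le E[\operatorname{sign}(X-x_0)V]+E[|V|1_{\{X=x_0\}}]$$
for all bounded $V$. Thus $|P|=1$ on $\{X\ne x_0\}$. Translation invariance of $\mathsf d$ gives $EP=0$.

Since $P$ is a function of $X$, it equals a constant $p$ on $\{X=x_0\}$. If this event has probability $m$, then $m|p|\le1-m$. As $\mathfrak h(\pm1)=1$ and $\mathfrak h(p)\ge-|p|$,
$$H\Phi\ge(1-m)-m|p|\ge0.$$
So $u$ is a subsolution.

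At a minimum of $w-\Phi$, (7.1) forces $\partial_\mu\Phi(X)=-\alpha/2$. Hence $H\Phi=\mathfrak h(\frac12)=-\frac12$, while $\partial_t\Phi\le\frac12$. So $w$ is a supersolution.

Again $u\le w$ at time $T$, but $u(t,\delta_0)=0>w(t,\delta_0)$ for $t<T$. ∎
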